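\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{THM}{Theorem}[section]
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\theoremstyle{definition}
\newtheorem{DEF}[THM]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\epsilon}
\newcommand{\as}{\mathfrak a}
\DeclareMathOperator{\Var}{Var}

\title{Joining rigidity and the isomorphism problem for Arnol'd flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the joinings of an Arnol'd flow whose rotation number is of Roth type with an arbitrary special flow over a rotation with logarithmic singularities: each ergodic joining is either the product or algebraic. For flows with one saddle we deduce a complete and explicit list of isomorphism invariants. An arithmetic hypothesis is necessary, since every smooth Arnol'd flow with Liouville rotation number is isomorphic to smooth Arnol'd flows with continuum many different rotation numbers.
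\end{abstract}
\maketitle

\section{\textbf{Introduction}}
Furstenberg \cite{Fu} proposed to compare two measure-preserving systems by listing the ways in which they can run side by side.

\begin{DEF}
A \textit{joining} of two flows \((M,T,\mu)\) and \((M',T',\mu')\) is a probability measure on \(M\times M'\) that has marginals \(\mu,\mu'\) and is invariant under every \(T_t\times T'_t\). The flows are \textit{disjoint} if \(\mu\otimes\mu'\) is their only joining.
\end{DEF}

Isomorphisms and factor maps give joinings, so a classification of joinings also solves the isomorphism problem. The model result is due to Ratner. She proved that isomorphisms and joinings of horocycle flows are algebraic \cite{Ra82,Ra83}, and that smooth time changes of horocycle flows are disjoint unless they are jointly cohomologous \cite{Ra87}. She also asked which other classes of flows are rigid in this sense; see the discussion in \cite{DK}. We study this question for area-preserving flows on the torus.

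\begin{DEF}\label{def:roof}
Put \(\ell(x)=-\log\{x\}\). A \textit{logarithmic roof} is a function on \(\T=\R/\Z\) of the form
\begin{equation}\label{eq:roof}
f(x)=\sum_{i}\big(A_i\,\ell(x-\theta_i)+B_i\,\ell(\theta_i-x)\big)+h(x),\qquad \inf f>0,
\end{equation}
where the sum is finite, \(A_i,B_i\ge0\), and \(h\) has bounded variation. The \textit{special flow} over an irrational \(\alpha\) under \(f\) is the flow \((x,s)\mapsto(x,s+t)\) on \(\T\times\R\) modulo \((x,s+f(x))\sim(x+\alpha,s)\). It is an \textit{Arnol'd flow} if \(\sum A_i\ne\sum B_i\).
\end{DEF}

Arnol'd \cite{Ar} showed that a smooth area-preserving flow on \(\T^2\) with non-degenerate fixed points and irrational rotation number splits into finitely many invariant discs and one ergodic component, and that the latter is such a special flow. The inequality \(\sum A_i\neq\sum B_i\) is generic when there are saddles, and automatic when there is exactly one. Sinai and Khanin \cite{SK} proved that typical Arnol'd flows are mixing, and Kochergin \cite{Ko} weakened the arithmetic hypothesis. Fayad and Kanigowski \cite{FK} established a switchable Ratner property, and with it mixing of all orders. Kanigowski, Lema\'nczyk and Ulcigrai \cite{KLU} proved disjointness of rescalings. Recently Zhai \cite{Zh} proved that a typical Arnol'd flow with one saddle has minimal self-joinings.

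These theorems compare an Arnol'd flow with itself or with its rescalings. For roofs with a jump instead of a logarithm, the size of the jump is known to be an invariant \cite{KS,DK}, and Dong and Kanigowski \cite{DK} deduced joining rigidity for the time changes of a fixed flow. For symmetric singularities in higher genus, see \cite{FKU,BU}. To our knowledge it has been open when two different Arnol'd flows are isomorphic, and even whether the rotation number can be recovered from the measurable dynamics.

The special flow over \(\alpha\) under \(f\) is a time change of a linear flow on a torus. The eigenvalues of that linear flow form the \textit{frequency module}
\[
\Gamma=\frac{\Z+\Z\alpha}{m},\qquad m=\int_\T f .
\]
We call a joining \textit{algebraic} if it comes from a common finite cover of the two tori on which the two time changes are cohomologous (Definition \ref{def:alg}). Recall that almost every \(\alpha\), and every algebraic irrational, is of Roth type. Our main result is the following.

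\begin{THM}\label{thm:main}
Let \(T\) be an Arnol'd flow over a rotation \(\alpha\) of Roth type. Let \(T'\) be the special flow over any irrational \(\beta\) under any logarithmic roof. Then every ergodic joining of \(T\) and \(T'\) is the product measure or is algebraic. In particular, \(T\) and \(T'\) are disjoint unless \(\Q\Gamma=\Q\Gamma'\).
\end{THM}

There is no condition on the number or the positions of the singularities, and \(T'\) may be the ergodic component of any of the smooth flows described above.

\begin{COR}\label{cor:iso}
Under the same assumptions, \(T\) and \(T'\) are isomorphic if and only if \(\Gamma=\Gamma'\) and the two time changes are cohomologous up to a translation. Moreover \(T\) is \(2\)-simple.
\end{COR}

With one saddle the cohomological equation can be solved completely. Call a roof \textit{regular} if
\begin{equation}\label{eq:regular}
f(x)=-A\log x-B\log(1-x)+h(x),\qquad h\in C^2(0,1),\quad |h''(x)|\le \frac{C}{x(1-x)},
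\end{equation}
with \(A>B\ge0\). The case \(A<B\) reduces to this one by \(x\mapsto-x\). Put
\[
c(f)=h(0^+)-h(1^-)-(A-B)\log m .
\]

\begin{THM}\label{thm:one}
Let \(T\) and \(T'\) be the special flows over \(\alpha\) and \(\beta\) under regular roofs \(f\) and \(g\). Let \(\alpha\) be of Roth type and \(\beta\) irrational. The following are equivalent.
\begin{enumerate}
\item \(T\) and \(T'\) are not disjoint.
\item \(T\) and \(T'\) are isomorphic.
\item \(A=A'\), \(B=B'\), \(c(f)=c(g)\), and \(\frac1{m'}\binom1\beta\in SL_2(\Z)\cdot\frac1m\binom1\alpha\).
\end{enumerate}
If \(\alpha=\beta\) and \(m=m'\), every non-product ergodic joining is the graph of a map \((x,s)\mapsto T'_{s+u(x)}(x,0)\) with \(u\in C(\T)\).
\end{THM}

Isomorphic flows can always be brought to the case \(\alpha=\beta\), \(m=m'\) by a change of cross-section. Taking \(f=g\) recovers the theorem of \cite{Zh}, now for every \(\alpha\) of Roth type.

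By the normal form of \cite{CV}, a smooth flow with one saddle has a regular roof. If the saddle has eigenvalues \(\pm\lambda\), then \(A=2/\lambda\) and \(B=1/\lambda\). If the ergodic component has area one, the closed orbit at flux distance \(u\) inside the saddle loop has period \(-\lambda^{-1}\log u+c(f)+o(1)\). So the oriented frequency module, the eigenvalue of the saddle and the regularized period of the loop form a complete set of invariants.

All of this fails for Liouville numbers.

\begin{THM}\label{thm:liouville}
Let \(\phi\) be a \(C^\infty\) area-preserving flow on \(\T^2\) with non-degenerate fixed points, whose ergodic component is an Arnol'd flow with Liouville rotation number. Then \(\phi\) is measurably isomorphic to continuum many \(C^\infty\) area-preserving flows whose rotation numbers are pairwise inequivalent under \(GL_2(\Q)\). These flows have the same fixed points as \(\phi\) and can be taken arbitrarily \(C^\infty\)-close to it.
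\end{THM}

The proof of Theorem \ref{thm:main} uses no Ratner property. It rests on one orthogonality argument in the style of Blum and Hanson \cite{BH}. Along a single orbit of \(T\), time shifts of an observable are almost orthogonal on windows only polynomially longer than the shifts. A fixed orbit of \(T'\) can therefore correlate with only boundedly many of these shifts. We use this three times: to show that \(\beta\) is of Roth type, that the two tori are commensurable, and that the two coordinates of a typical point keep a constant transverse offset. The last step also uses the logarithmic shear, and the fact that two orbits fall out of step by very few iterates of the rotation. That fact plays a similar role in the large shearing argument of \cite{Zh}. Theorem \ref{thm:liouville} is an Anosov--Katok construction \cite{AK}, with polynomial estimates as in \cite{FSW}.

\medskip
\noindent\textbf{Relevant Questions:} We do not treat Diophantine numbers that are not of Roth type. Is Theorem \ref{thm:one} true for all of them? We also do not know whether Theorem \ref{thm:main} holds when both roofs are symmetric, since our argument needs one of the two flows to be mixing.

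\medskip
\noindent\textbf{Outline of Paper:} Section \ref{sec:join} sets up the torus model and defines algebraic joinings. Section \ref{sec:flows} contains the estimates for a single flow. Theorem \ref{thm:main} and Corollary \ref{cor:iso} are proved in Section \ref{sec:main}, Theorem \ref{thm:one} in Section \ref{sec:one}, and Theorem \ref{thm:liouville} in Section \ref{sec:liouville}.

\section{\textbf{Joinings}}\label{sec:join}
Given \(\alpha\) and a roof \(f\) of mean \(m\), let
\[
\Lambda=\Lambda(\alpha,m)=\Z(1,0)+\Z(-\alpha,m),\qquad M=\R^2/\Lambda .
\]
Thus \((0,jm)\equiv(j\alpha,0)\) modulo \(\Lambda\), and \(\Lambda\) contains no non-zero vertical vector. Let \(\tau\) be the \(\Lambda\)-periodic function with \(\tau(x,y)=f(x)/m\) for \(0\le y<m\). We identify the special flow with the flow \(T\) that moves upwards on \(M\) with speed \(1/\tau\), and call \(\tau\) its \textit{density}. The flow is defined off countably many vertical lines. It is ergodic for \(\mu=\tau\,dp\), where \(dp\) is Haar measure. Put
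\[
\sigma(p,n)=\int_0^n\tau(p+(0,y))\,dy\qquad(n\in\R),
\]
and let \(v(p,\cdot)\) be the inverse function of \(\sigma(p,\cdot)\). Then
\[
T_{\sigma(p,n)}p=p+(0,n),\qquad T_tp=p+(0,v(p,t)).
\]
With \(\tau_0=\inf\tau>0\) we have \(|\sigma(p,n)|\ge\tau_0|n|\), and \(t\mapsto T_tp\) is \(\tau_0^{-1}\)-Lipschitz. Objects attached to the second flow carry a prime. We write \(R_t=T_t\times T'_t\).

The dual lattice \(\Lambda^*\) consists of the vectors \((i,(l+i\alpha)/m)\) with \(i,l\in\Z\). The second coordinate identifies it with \(\Gamma\). If \(\Q\Gamma=\Q\Gamma'\), there is therefore a unique linear map \(L\) with
\[
L(0,1)=(0,1),\qquad L(\Q\Lambda)=\Q\Lambda' .
\]
Its transpose matches the vectors of \(\Q\Lambda'^*\) and \(\Q\Lambda^*\) that have the same second coordinate. We have \(L\Lambda=\Lambda'\) if and only if \(\Gamma=\Gamma'\). In that case
\begin{equation}\label{eq:det}
\frac1{m'}\binom1\beta=P\cdot\frac1m\binom1\alpha\ \text{ with }P\in GL_2(\Z),\qquad \det L=\frac{m'}m\det P .
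\end{equation}

\begin{DEF}\label{def:alg}
Suppose \(\Q\Gamma=\Q\Gamma'\), and let \(k\ge1\) be the least integer with \(kL\Lambda\subset\Lambda'\). A joining \(\rho\) is \textit{algebraic} if there are \(w\in\R^2\) and a measurable \(u:\R^2/k\Lambda\to\R\) such that
\begin{equation}\label{eq:coh}
\sigma(p,n)-\sigma'(Lp+w,n)=u(p+(0,n))-u(p)
\end{equation}
for every \(n\) and almost every \(p\), and \(\rho\) is the image of the lift of \(\mu\) to \(\R^2/k\Lambda\) under
\[
p\mapsto\big(p \bmod\Lambda,\ \Phi(p)\big),\qquad \Phi(p)=T'_{u(p)}(Lp+w).
\]
\end{DEF}

Equation \eqref{eq:coh} says that \(\tau\) and \(\tau'(L\cdot+w)\) are cohomologous for the vertical linear flow. Equivalently, \(\Phi\) intertwines the lift of \(T\) with \(T'\). If \(\Gamma=\Gamma'\), then \(k=1\) and \(\Phi\) is an isomorphism.

A flow is \textit{\(2\)-simple} if each of its ergodic self-joinings is the product or the graph of an automorphism. It has \textit{minimal self-joinings} if, in addition, its only automorphisms are the maps \(T_t\). For weakly mixing flows these properties imply their analogues of all orders \cite{Ry}.

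\section{\textbf{Special flows with singularities}}\label{sec:flows}
We write \(\|x\|\) for the distance from \(x\) to \(\Z\), and \(f^{(n)}\) for the Birkhoff sums of \(f\).

\medskip
\noindent\textbf{Assumptions on the base rotation.} The number \(\alpha\) is of \textit{Roth type} if for each \(\e>0\) there is \(c_\e>0\) with \(\|n\alpha\|\ge c_\e n^{-1-\e}\) for all \(n\geq1\). In this case Koksma's inequality and the discrepancy bound for \((n\alpha)\) \cite[Chapter 2]{KN} give
\begin{equation}\label{eq:koksma}
\Big|\varphi^{(n)}(x)-n\int\varphi\Big|\le C_\e\, n^{\e}\Var\varphi
\end{equation}
for all \(x\), all \(n\ge1\) and all \(\varphi\) of bounded variation. In particular, orbit segments of length \(n\) are \(O(n^{-1+\e})\)-dense.

\medskip
\noindent\textbf{Assumptions on the roof function.} All roofs are of the form \eqref{eq:roof}. We put
\[
\as=\frac1m\sum_i(B_i-A_i),\qquad d(x)=\min_i\|x-\theta_i\| .
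\]
For \(s>0\), let \(f_s\) be the function obtained from \(f\) by replacing \(\ell\) with \(\min(\ell,-\log s)\). It agrees with \(f\) where \(d\ge s\). It has variation \(O(\log\frac1s)\) and mean \(m-O(s)\).

The class of logarithmic roofs is stable under finite covers and changes of cross-section.

\begin{LEM}\label{lem:section}
Let \(T'\) be the flow over \(\beta\) under a logarithmic roof \(g\). Let \(\Lambda_0=\Lambda(\alpha_0,m_0)\), and let \(L\) be an invertible linear map with \(L(0,1)=(0,1)\) and \(L\Lambda_0\subset\Lambda'\). Then the flow on \(\R^2/\Lambda_0\) with density \(\tau'\circ L\) is isomorphic to the flow over \(\alpha_0\) under a logarithmic roof \(g_0\) of mean \(m_0\), by a map that moves each point along its vertical line. If \(g\) is asymmetric, so is \(g_0\).

If \(L\Lambda_0=\Lambda'\) and \(g\) is \(C^2\) off \(0\), then \(g_0\) is \(C^2\) off \(0\), and \(g_0(x)-g((\det L)x)\) is \(C^2\) near \(0\).
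\end{LEM}

\begin{proof}
Fix \(0<c<\inf g/m'\), and let \(b\) be a smooth probability density supported in a short interval \((0,\e)\). The density equal to \(c+(g(x)-cm')b(y)\) for \(0\le y<m'\) also represents the special flow under \(g\). Passing to it moves points along vertical lines, so we may use it in place of \(\tau'\).

Choose \(y_0\in(-m_0,0)\) such that the line \(L(\R\times\{y_0\})\) misses the finitely many lifts to \(\R^2/L\Lambda_0\) of the singular points \((\theta_i,0)\). For small \(\e\) it also misses the lifts of the segments \(\{\theta_i\}\times[0,\e]\). The return map to the circle \(\{y=y_0\}\) is the rotation by \(\alpha_0\), and the return time is a locally finite sum
\[
g_0(x)=cm_0+\sum_j\chi_j(x)\big(g((\det L)x+j\beta)-cm'\big).
\]
Here each \(\chi_j\) is smooth, and is identically \(0\) or \(1\) near any point where the \(j\)-th term is singular. Each lift of each singular point is met exactly once. Hence \(g_0\) is a logarithmic roof, and \(\sum(B_i-A_i)\) is multiplied by \(\pm[\Lambda':L\Lambda_0]\). The density has mean \(1\), so \(g_0\) has mean \(m_0\). The last statement can be read from the formula.
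\end{proof}

The next lemma is the shearing estimate of \cite{SK}, in a form that holds along every orbit.

\begin{LEM}[Shearing]\label{lem:shear}
Let \(\alpha\) be of Roth type and let \(\eta,\e>0\). Let \(J\to\infty\) and \(r\) vary so that \(rJ\to0\) and \(rJ\ge(\log J)^{-2}\). For large \(J\) there is a set \(E\subset M\), depending only on the coordinate \(x\) of \((x,y)\in\T\times[0,m)\), with the following properties. It occupies at most the proportion \(\eta\) of every vertical segment of length at least \(J^{1+\e}\). For \(p\notin E\), \(|n|\le2J\) and \(|\delta|\le r\),
\begin{gather}
|\sigma(p,n)-n|\le\eta J,\label{eq:shear0}\\
\big|\sigma(p+(\delta,0),n)-\sigma(p,n)-\as\,\delta\, n\log J\big|\le\eta\, rJ\log J.\label{eq:shear}
\end{gather}
\end{LEM}

\begin{proof}
By rescaling time we may assume \(m=1\). Fix a small \(\zeta>0\) and put \(s=J^{-1+\zeta}\). Let \(\varphi\) be the pointwise derivative of \(f_s-h\). It has mean \((1-\zeta)\as\log J\), and its variation and supremum are \(O(1/s)\). If \(d(x)>\zeta/J\) and \(|\delta|\le r\), then for large \(J\)
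\[
\Big|f(x+\delta)-f(x)-\int_0^\delta\varphi(x+t)\,dt\Big|\le \omega(x),
\]
where
\[
\omega(x)=\frac{Cr}{d(x)}\,\mathbf 1_{\{\zeta/J<d(x)\le2s\}}+\Var\big(h;[x-r,x+r]\big).
\]
For large \(J\) we have \(\int\omega\le C\zeta r\log J\) and \(\Var\omega\le C\), with \(C\) independent of \(\zeta\).

Let \(E\) consist of the points whose coordinate \(x\) satisfies
\[
\min_{|j|\le3J}d(x+j\alpha)\le\zeta/J\qquad\text{or}\qquad\sum_{|j|\le3J}\omega(x+j\alpha)>\sqrt\zeta\,rJ\log J .
\]
Consider an orbit segment of length at least \(J^{1+\e}\). By \eqref{eq:koksma}, the first condition holds on a proportion at most \(C\zeta+o(1)\) of it. Also by \eqref{eq:koksma}, the average of the sum along it is at most \(C\zeta rJ\log J+O(J^{-c})\) for some \(c>0\). Since \(rJ\log J\ge1/\log J\), Markov's inequality shows that \(E\) occupies a proportion \(O(\sqrt\zeta)\).

Now let \(p\notin E\). We have \(\sigma(p,n)=\pm\sum_jc_jf(x+j\alpha)\), where \(j\) runs over an interval, \(\sum c_j=|n|\), and \(c_j=1\) except at the two ends. The same weights serve for \(p+(\delta,0)\). Applying \eqref{eq:koksma} to \(f_{\zeta/J}\) gives \eqref{eq:shear0}. Applying it to \(\varphi\), with exponent \(\zeta/2\), bounds the left side of \eqref{eq:shear} by
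\[
2|\as|\zeta\, rJ\log J+O(rJ^{1-\zeta/2})+\sqrt\zeta\,rJ\log J .
\]
It remains to take \(\zeta\) small.
\end{proof}

\begin{LEM}\label{lem:typical}
Let \(\e>0\). Almost every \(p\in M\) has the following properties.
\begin{enumerate}
\item[(a)] \(v(p,t)/t\to1\) as \(|t|\to\infty\), and \(\sup_n|\sigma(p,n)|/(1+|n|)<\infty\).
\item[(b)] As \(N\to\infty\), uniformly in \(|n|,|t|\le N\) and \(|\delta|\le N^{-1-\e}\),
\[
\sigma(p+(\delta,0),n)-\sigma(p,n)\to0,\qquad \operatorname{dist}\big(T_t(p+(\delta,0)),T_tp\big)\to0 .
\]
\item[(c)] If \(\alpha\) is of Roth type, then \(|\sigma(p,t)-t|\le N^\e\) and \(|v(p,t)-t|\le N^\e\) for all large \(N\) and all \(|t|\le N\).
\item[(d)] If \(\alpha\) is of Roth type, \(\as\ne0\), and \(\psi\) is a given continuous real function with \(\int\psi\,d\mu=0\), then
\[
\lim_{|J|\to\infty}\ \sup_{S\ge|J|^{1+\e}}\Big|\frac1S\int_0^S\psi(T_sp)\,\psi(T_{s+J}p)\,ds\Big|=0 .
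\]
\end{enumerate}
\end{LEM}

\begin{proof}
Assume \(m=1\). Part (a) is the ergodic theorem.

For (b), let \(\omega_r(x)=\min(1,\sup_{|\delta|\le r}|f(x+\delta)-f(x)|)\). Then \(\int\omega_r=O(r\log\frac1r)\). For \(r=N^{-1-\e}\), the sum \(\sum_{|j|\le3N}\omega_r(x+j\alpha)\) has integral \(O(N^{-\e}\log N)\). This is summable over \(N=2^i\), so these sums tend to \(0\) almost everywhere. That proves the first limit. The second follows from the first, applied with a smaller \(\e\) at \(n=v(p,t)\), because orbits are Lipschitz in time.

For (c), the Borel--Cantelli lemma gives \(d(x+j\alpha)\ge N^{-2}\) for \(|j|\le3N\), for almost every \(x\) and all large \(N\). Apply \eqref{eq:koksma} to \(f_{N^{-2}}\).

For (d), let \(|J|\to\infty\) and \(S\ge|J|^{1+\e}\). Put \(Y=v(p,S)\sim S\) and \(p_y=p+(0,y)\). The integral in (d) equals \(\int_0^Y(\tau\psi)(p_y)\,\psi(T_Jp_y)\,dy\). Approximate \(\tau\psi\) in \(L^1(dp)\) by functions from a countable dense subset of \(C(M)\). By the ergodic theorem it then suffices to show that \(I(0)\to0\) for each continuous \(\varphi\), where
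\[
I(t)=\frac1Y\int_0^Y\varphi(p_y)\,\psi(T_{J+t}p_y)\,dy .
\]
Fix \(t\ne0\). By \eqref{eq:koksma} there is an integer \(0\le n\le|J|^{1+\e/2}\) with \((0,n)\equiv(\delta,0)\) and \(\as\delta J\log|J|\to-t\). Put \(H=v(p_y,J+t)\). By Lemma \ref{lem:shear}, outside a proportion \(o(1)\) of the \(y\in[0,Y]\) we have \(H=J(1+o(1))\) and
\[
\sigma(p_y+(\delta,0),H)=J+t+\as\delta H\log|J|+o(1)=J+o(1).
\]
For these \(y\), the point \(T_Jp_{y+n}=T_J(p_y+(\delta,0))\) is within \(o(1)\) of \(T_{J+t}p_y\). As \(n=o(Y)\), it follows that \(I(t)-I(0)\to0\). Average this over \(t\in[0,C]\) with \(C\in\mathbb N\), and put \(\psi_C=\frac1C\int_0^C\psi\circ T_t\,dt\). We obtain
\[
\limsup|I(0)|\le\limsup\frac{\|\varphi\|_\infty}{\tau_0Y}\int_0^S|\psi_C(T_{s+J}p)|\,ds=\frac{\|\varphi\|_\infty}{\tau_0}\|\psi_C\|_{L^1(\mu)} .
\]
The right side tends to \(0\) as \(C\to\infty\), by ergodicity.
\end{proof}

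Letting \(S\to\infty\) in (d) shows that \(T\) is mixing.

\section{\textbf{Joinings of two special flows}}\label{sec:main}
In this section \(T\) and \(T'\) are as in Theorem \ref{thm:main}, and \(\rho\) is an ergodic joining different from \(\mu\otimes\mu'\).

\subsection{The orthogonality argument}
The following proposition says that a point of \(M'\) cannot be joined to many time shifts of the same point of \(M\). It is important that \(K\) does not depend on \(\kappa\).

\begin{PROP}\label{prop:key}
There is an integer \(K\ge2\) such that for all \(\e,\kappa>0\) there are a set \(G\) with \(\rho(G)>1-\kappa\) and constants \(C_0,N_0\) with the following property. For \(N\ge N_0\) and \(Q\ge1\), the set \(G\) does not contain \(K\) points
\[
z_i=(p_i,p_i')=\big(p+(\delta_i,b_i),\ p'+(\delta_i',b_i')\big),\qquad 1\le i\le K,
\]
such that
\[
|\delta_i|,|\delta_i'|\le N^{-1-\e},\qquad |b_i'|\le Q,\qquad|b_i|\le N,\qquad|b_i-b_j|\ge C_0Q\quad(i\ne j).
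\]
Moreover, on \(G\) Lemma \ref{lem:typical}(b) holds uniformly in both coordinates for every exponent, and \(|\sigma(\cdot,n)|,|\sigma'(\cdot,n)|\le C(1+|n|)\) for a constant \(C\).
\end{PROP}

\begin{proof}
Since \(\rho\ne\mu\otimes\mu'\), there are continuous real functions \(\psi\) on \(M\) and \(\varphi\) on \(M'\), of mean zero and bounded by \(1\), with \(\gamma=\int\psi\otimes\varphi\,d\rho>0\). Take \(K>8/\gamma^2\). By Egorov's theorem, choose \(G\) so that the last sentence of the statement holds, the ergodic averages of \(\psi\otimes\varphi\) converge uniformly on \(G\), and Lemma \ref{lem:typical}(d) holds uniformly on \(G\) with exponent \(\e/4\).

Suppose that \(z_1,\dots,z_K\) are as described, with \(C_0\ge1\). Then \(Q\le2N\). Put \(S=N^{1+\e/2}\) and \(t_i=\sigma'(p_i',b_1'-b_i')\), so that \(|t_i|\le3CQ=O(N)\). In \(L^2([0,S],ds/S)\) consider the vectors
\[
\xi(s)=\varphi(T'_sp_1'),\qquad\xi_i(s)=\psi(T_{s+t_i}p_i),
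\]
all of norm at most \(1\). Below, \(o(1)\) refers to \(N\to\infty\).

We have \(T'_{t_i}p_i'=p_1'+(\delta_i'-\delta_1',0)\). By Lemma \ref{lem:typical}(b), \(\xi(s)=\varphi(T'_{s+t_i}p'_i)+o(1)\) on \([0,S]\). Since \(t_i=o(S)\), this gives
\[
\langle\xi,\xi_i\rangle=\gamma+o(1).
\]

For \(i\ne j\) put \(t_{ij}=\sigma(p_i,b_j-b_i)\). Then \(T_{t_{ij}}p_i=p_j+(\delta_i-\delta_j,0)\), so \(\xi_j(s)=\psi(T_{s+t_j+t_{ij}}p_i)+o(1)\) in the same way. Hence
\[
\langle\xi_i,\xi_j\rangle=\frac1S\int_0^S\psi(T_sp_i)\,\psi(T_{s+J}p_i)\,ds+o(1),\qquad J=t_{ij}+t_j-t_i .
\]
Here \(|J|=O(N)\) and \(|J|\ge(\tau_0C_0-6C)Q\). If \(C_0\) and \(N\) are large, Lemma \ref{lem:typical}(d) gives \(|\langle\xi_i,\xi_j\rangle|\le\gamma^2/8\). Therefore
\[
\gamma-o(1)\le\Big\|\frac1K\sum_i\xi_i\Big\|\le\Big(\frac1K+\frac{\gamma^2}8\Big)^{1/2}<\frac\gamma2,
\]
which is false for large \(N\).
\end{proof}

\subsection{Step 1}
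We first compare the two base rotations.

\begin{PROP}\label{prop:comm}
The number \(\beta\) is of Roth type, and \(\Q\Gamma=\Q\Gamma'\).
\end{PROP}

\subsection{Proof of Step 1}
We use Proposition \ref{prop:key} with \(\kappa=1/(2K)\). Then every set of measure greater than \(1/2\) contains, for each \(t\), a point \(z\) with
\begin{equation}\label{eq:AP}
z_i=R_{it}z\in G\qquad(1\le i\le K).
\end{equation}

Suppose that \(\|n\beta\|\le n^{-1-2\e}\) for some \(\e>0\) and infinitely many \(n\). Put \(t=nm'\). Take \(z=(p,p')\) satisfying \eqref{eq:AP} in a fixed set on which Lemma \ref{lem:typical}(a) is uniform for both flows. Then
\[
p_i'=p'+(\pm i\|n\beta\|,\,o(t)),\qquad p_i=p+(0,\,it+o(t)).
\]
For large \(n\) this contradicts Proposition \ref{prop:key}, with \(N=2Kt\) and \(Q=t/(2C_0)\). So \(\beta\) is of Roth type, and Lemma \ref{lem:typical}(c) applies to both flows.

We claim next that for large \(N\) the box
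\[
\mathcal B_N=\big\{(\delta,n,\delta',n'):\ |\delta|,|\delta'|\le N^{-3},\ |n|\le N^{2500},\ N\le n'-n\le2N\big\}
\]
contains no point of \(\Lambda\times\Lambda'\). Suppose it does, and put \(t=n'\). Take \(z\) satisfying \eqref{eq:AP} in a fixed set on which Lemma \ref{lem:typical}(c) is uniform, with exponent \(10^{-4}\). With errors at most \(\sqrt N\) in the second coordinates,
\[
p_i'=p'+(0,in')=p'+(-i\delta',0),\qquad p_i=p+(0,in')=p+(-i\delta,\,i(n'-n)).
\]
This contradicts Proposition \ref{prop:key}, with \(\e=1\), \(Q=\sqrt N\), and \(3KN\) in place of \(N\).

Khinchin's flatness theorem (see \cite{KaL}) states that if a convex body in \(\R^4\) contains no point of a lattice, then some non-zero vector of the dual lattice, viewed as a linear form, oscillates on the body by at most an absolute constant. Identify \(\Lambda^*\times\Lambda'^*\) with \(\Z^2\times\Z^2\). For \(r=(\mathbf n,\mathbf n')\) in this group, let \(F(r)\in\Gamma\) and \(F'(r)\in\Gamma'\) be the second coordinates of the two dual vectors. Applying the theorem to \(\mathcal B_N\), we get for every large \(N\) a vector \(r\ne0\) with
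\begin{equation}\label{eq:res}
|r|\ll N^3,\qquad|F(r)+F'(r)|\ll N^{-2500},\qquad|F'(r)|\ll N^{-1}.
\end{equation}
Since \(\alpha\) and \(\beta\) are of Roth type,
\begin{equation}\label{eq:low}
|F(r)|\gg|r|^{-2}\ \text{ if }\mathbf n\ne0,\qquad|F'(r)|\gg|r|^{-2}\ \text{ if }\mathbf n'\ne0 .
\end{equation}
Let \(r_j\) satisfy \eqref{eq:res} for \(N=N_j\), where \(N_{j+1}=N_j^{10}\) and \(N_1\) is large. Comparing \eqref{eq:res} with \eqref{eq:low} shows that \(\mathbf n_j'\ne0\). Hence \(|F'(r_j)|\gg N_j^{-6}\).

\textit{Two consecutive vectors are linearly independent.} Otherwise \(r_{j+1}=cr_j\) with \(|c|\ge1/|r_j|\). Then \(|F'(r_{j+1})|\gg N_j^{-9}\), whereas \eqref{eq:res} gives \(|F'(r_{j+1})|\ll N_j^{-10}\).

\textit{Three consecutive vectors are linearly dependent.} The vectors \(\mathbf n'_j,\mathbf n'_{j+1},\mathbf n'_{j+2}\in\Z^2\) satisfy a non-trivial integer relation with coefficients \(\ll N_j^{600}\). Let \(r\) be the same combination of \(r_j,r_{j+1},r_{j+2}\). Then \(\mathbf n'=0\), \(|r|\ll N_j^{900}\) and \(|F(r)|\ll N_j^{-1900}\). By \eqref{eq:low}, \(r=0\).

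So all the \(r_j\) lie in one rational plane \(V\). Let \(\Omega\) generate \(\bigwedge^2(V\cap\Z^4)\). Then \(r_j\wedge r_{j+1}\) is a non-zero integer multiple of \(\Omega\), and its contraction with \(F+F'\) has norm \(\ll N_j^{30-2500}\). Letting \(j\to\infty\), we see that the contraction of \(\Omega\) vanishes. Thus \(F=-F'\) on \(V\). Consequently \(F\) embeds the rank two group \(V\cap\Z^4\) in \(\Gamma\cap\Gamma'\), and \(\Q\Gamma=\Q\Gamma'\). \qed

\subsection{Step 2}
After passing to a common cover, both flows live on one torus. We show that the two coordinates then keep a constant transverse offset.

\begin{PROP}\label{prop:offset}
Suppose \(\beta=\alpha\) and \(m'=m\), so that \(M'=M\). Then there is \(w\in M\) such that \(p'\) lies on the vertical line through \(p+w\) for \(\rho\)-almost every \((p,p')\).
\end{PROP}

\subsection{Proof of Step 2}
Assume \(m=1\). Parametrize the orbit of \(z=(p,p')\) by the height of its second coordinate:
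\[
z[y]=R_{\sigma'(p',y)}z=\big(p+(0,\,y+W(z,y)),\ p'+(0,y)\big).
\]
The flow \(z\mapsto z[y]\) is a time change of \(R\). It preserves the ergodic probability measure \(\rho/\tau'(p')\). The function \(W\) is a cocycle over it, and records the vertical change of the offset \(p-p'\).

Let \(I=K^2\), and apply Proposition \ref{prop:key} with \(\e=1\) and \(\kappa=\tau_0'/(20(I+1))\). By the ergodic theorem and Lemma \ref{lem:typical}(c), there are a set \(Z\) of positive measure and \(Y_0\) such that, for \(z\in Z\) and \(Y\ge Y_0\),
\begin{equation}\label{eq:Z}
\big|\{y\in[0,Y]:z[y]\notin G\}\big|\le\frac{Y}{10(I+1)},\qquad\sup_{0\le y\le Y}|W(z,y)|\le Y^{1/100}.
\end{equation}

\medskip
\noindent\textit{Claim. The numbers \(W(z,y)\) with \(z,z[y]\in Z\) are bounded.}
\medskip

Let \(z\) and \(\tilde z=z[y_*]=(\tilde p,\tilde p')\) lie in \(Z\). Put \(H_0=W(z,y_*)\) and \(J=|H_0|\), so that \(\tilde p-\tilde p'=p-p'+(0,H_0)\). We derive a contradiction when \(J\) is large; \(o(1)\) refers to \(J\to\infty\). Put \(C_1=C(1+2C_0)\), and fix \(\omega\ge1\) with \(|\as|\omega>2C_1+2\).

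By \eqref{eq:koksma} there are \(y_0\in[0,J^5]\) and an integer \(n\in[0,J^2]\) with
\[
\tilde p'+(0,y_0)=p'+(e,0),\quad|e|\le J^{-4},\qquad(0,n)\equiv(\delta,0),\quad\delta=\frac{\omega+o(1)}{J\log J}.
\]
Let \(E\) be given by Lemma \ref{lem:shear} for \(T\), with \(r=2I\omega/(J\log J)\), \(\eta=1/(20I\omega)\) and \(\e=1\). The error in \eqref{eq:shear} is then at most \(1/10\). By \eqref{eq:Z}, used with \(Y=2J^6\), there is \(y\in[0,J^6]\) such that
\[
x:=p+(0,y)\notin E,\qquad z_i:=z[y+in]\in G,\qquad\tilde z_i:=\tilde z[y+y_0+in]\in G
\]
for all \(0\le i\le I\). With \(x'=p'+(0,y)\) these points are
\begin{align*}
z_i&=(p_i,p_i')=\big(x+(i\delta,b_i),\ x'+(i\delta,0)\big),\\
\tilde z_i&=(\tilde p_i,\tilde p_i')=\big(x+(e+i\delta,\tilde b_i),\ x'+(e+i\delta,0)\big),
\end{align*}
where \(|b_i|\le J^{1/10}\) and \(|\tilde b_i-H_0|\le J^{1/10}\).

Apply Proposition \ref{prop:key} with \(N=J^{1/4}\) and \(Q=1\). It shows that the \(b_i\) are covered by \(K-1\) intervals of length \(2C_0\), and so are the \(\tilde b_i\). As \(I+1>(K-1)^2\), there are \(i<j\) with
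\[
|b_i-b_j|\le2C_0,\qquad|\tilde b_i-\tilde b_j|\le2C_0 .
\]
Put \(n_*=(j-i)n\). The flow time from \(z_i\) to \(z_j\) can be read in either coordinate:
\[
\sigma'(p_i',n_*)=\sigma(p_i,n_*+b_j-b_i)=\sigma(p_i,n_*)-\sigma(p_j,b_i-b_j).
\]
The same holds for \(\tilde z_i\) and \(\tilde z_j\). Since \(z_j,\tilde z_j\in G\), we get
\[
|\sigma'(p_i',n_*)-\sigma(p_i,n_*)|\le C_1,\qquad|\sigma'(\tilde p_i',n_*)-\sigma(\tilde p_i,n_*)|\le C_1 .
\]
Now \(\tilde p_i'=p_i'+(e,0)\) and \(\tilde p_i=p_i+(e,H)\), where \(H=\tilde b_i-b_i\) satisfies \(|H|=J(1+o(1))\). All heights involved are at most \(J^3\). By Lemma \ref{lem:typical}(b) at \(z_i\), dropping \(e\) costs only \(o(1)\). Therefore
\begin{equation}\label{eq:para}
\big|\sigma(p_i+(0,H),n_*)-\sigma(p_i,n_*)\big|\le2C_1+o(1).
\end{equation}
On the other hand, by the cocycle identity the difference in \eqref{eq:para} equals
\[
\sigma(p_i+(0,n_*),H)-\sigma(p_i,H)=\sigma(x+(j\delta,b_i),H)-\sigma(x+(i\delta,b_i),H).
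\]
Apply \eqref{eq:shear} at \(x\) four times, with displacements \(i\delta,j\delta\) and heights \(b_i,\tilde b_i\). The last expression is within \(1\) of \(\as(j-i)\delta H\log J\), whose modulus is at least \(|\as|\omega-o(1)\). This contradicts \eqref{eq:para} and proves the claim.

By the claim and ergodicity,
\[
U(z)=\operatorname*{ess\,sup}_{y:\ z[y]\in Z}W(z,y)
\]
is finite almost everywhere. The cocycle identity gives \(U(z[y])=U(z)-W(z,y)\). Hence \(p-p'+(0,U(z))\) is an invariant function with values in \(M\), and so it is constant. \qed

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let \(\rho\) be a non-product ergodic joining. By Proposition \ref{prop:comm}, the map \(L\) and the integer \(k\) of Definition \ref{def:alg} are defined. Lift both flows to \(M_0=\R^2/k\Lambda\), where they have densities \(\tau\) and \(\tau'\circ L\). Lift \(\rho\) to \(M_0\times M_0\), and let \(\tilde\rho\) be an ergodic component of the lift. It projects onto \(\rho\), and it is a non-product joining of the two lifted flows.

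The map \(\operatorname{diag}(k,1)\) sends \(\Lambda(\alpha,km)\) onto \(k\Lambda\). By Lemma \ref{lem:section}, both lifted flows become flows over \(\alpha\) under logarithmic roofs of mean \(km\), after moving points along vertical lines. The first roof is asymmetric. So Proposition \ref{prop:offset} applies. Keeping the notation \(T,T'\) for the lifts, we obtain \(w\in M_0\) and a measurable function \(\hat u\) with
\[
p'=T'_{\hat u(z)}(p+w)\qquad\text{for \(\tilde\rho\)-almost every }z=(p,p').
\]
The function \(\hat u\) is unique because there are no periodic orbits. It follows that
\[
\hat u(R_tz)-\hat u(z)=t-\sigma'(p+w,v(p,t)),
\]
and the right side depends only on \(p\) and \(t\). Let \(u(p)\) be the smallest median of the conditional distribution of \(\hat u\) given \(p\). Then \(u\) has the same increments as \(\hat u\). So \(\hat u(z)-u(p)\) is invariant, hence constant, and we absorb the constant into \(u\). Projecting to \(M\times M'\) and renaming \(Lw\) as \(w\), we obtain \eqref{eq:coh} and the required description of \(\rho\).
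\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iso}]
If \(\Gamma=\Gamma'\) and \eqref{eq:coh} holds, then \(\Phi\) is an isomorphism. Conversely, the graph of an isomorphism is an algebraic joining with \(\Phi(p+\lambda)=\Phi(p)\) for all \(\lambda\in\Lambda\). Thus \(L\lambda\) differs from a vector of \(\Lambda'\) by a vertical vector. Since \(\Q\Lambda'\) contains no non-zero vertical vector, \(L\Lambda\subset\Lambda'\). The map \(\Phi\) sends each vertical line onto a vertical line, and identifies \([\Lambda':L\Lambda]\) distinct lines of \(M\). Injectivity therefore gives \(L\Lambda=\Lambda'\). Finally, if \(T'=T\), every algebraic joining is the graph of an automorphism.
\end{proof}

\section{\textbf{Flows with one saddle}}\label{sec:one}
We now solve the cohomological equation for regular roofs. Let \(p_k/q_k\) be the convergents of \(\alpha\), let \(a_k\) be its partial quotients, and put \(e_k=q_k\alpha-p_k\).

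\begin{LEM}\label{lem:coh}
Let \(\alpha\) be of Roth type and let \(f\) be a regular roof. Let \(g\) be a roof of the form \eqref{eq:regular} with the same mean and arbitrary constants \(A',B'\ge0\).
\begin{enumerate}
\item[(a)] If \(A=A'\), \(B=B'\) and \(c(f)=c(g)\), then \(f-g\) is the coboundary of a continuous function.
\item[(b)] If \(f-g(\cdot+\theta)\) is the coboundary of a measurable function, then \(A=A'\), \(B=B'\), \(c(f)=c(g)\), and \(\theta\in\Z+\Z\alpha\).
\end{enumerate}
\end{LEM}

\begin{proof}
Assume \(m=1\) and put \(D=f-g\).

(a) Here \(D\) is continuous on \(\T\), has mean zero, and satisfies \(|D''(x)|\le C/\|x\|\). Integrate by parts once, and a second time on \(\{\|x\|\ge1/|n|\}\). This gives \(\hat D(n)=O(n^{-2}\log|n|)\) for \(|n|\ge2\). The points \(n\alpha\) with \(0\le n\le N\) are \(c_\e N^{-1-\e}\)-separated, so \(\sum_{1\le n\le N}\|n\alpha\|^{-1}\ll N^{1+2\e}\). Hence \(\sum_{n\ne0}|\hat D(n)|/\|n\alpha\|<\infty\), and the Fourier series of the solution converges absolutely.

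(b) Put \(\varphi=f-g(\cdot+\theta)=u(\cdot+\alpha)-u\). Translations are continuous in measure, so
\begin{equation}\label{eq:meas}
\varphi^{(n)}(\cdot+\delta)-\varphi^{(n)}\to0\quad\text{in measure as \(\delta\to0\), uniformly in \(n\).}
\end{equation}
Let \(t_k\) be the difference between \(q_k\theta\) and the nearest integer. We write \(q=q_k\) and use the bound \(|f''|,|g''|\le C\|x\|^{-2}\).

\textit{First, \(t_k\to0\).} Suppose \(|t_k|\ge c>0\) along a subsequence, and put \(n=\lfloor cq/2\rfloor\). For \(|i|<n\) we have \(\|q(\theta+i\alpha)\|\ge c/2\). So the \(2n\) singular points \(-i\alpha\) and \(-\theta-i\alpha\) of \(\varphi^{(n)}\), with \(0\le i<n\), are \(c/(2q)\)-separated. Let \(\delta=\eta/q\) with \(\eta\) small and fixed. On each interval \(-i\alpha+[\delta,4\delta]\),
\[
(\varphi^{(n)})''\ge\frac{A}{32\delta^2}-\frac{Cq^2}{c^2}\ge\frac A{64\delta^2}.
\]
Hence the second difference of \(\varphi^{(n)}\) with step \(\delta\) is at least \(A/64\) on a set of measure \(n\delta\ge c\eta/4\). This contradicts \eqref{eq:meas}.

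Since \(p_kq_{k-1}-p_{k-1}q_k=\pm1\), there are integers \(j,j'\) with \(jp_l-j'q_l=q_l\theta-t_l\) for \(l=k-1,k\). Put \(\delta_k=\theta-j\alpha+j'\). Then
\begin{equation}\label{eq:sys}
t_l=je_l+q_l\delta_k\qquad(l=k-1,k).
\end{equation}
This system has determinant \(\pm1\). Solving it gives \(j=o(q)\) and \(\delta_k=o(1/q)\). For \(\Delta=g(\cdot+\theta)-g\) and \(n\alpha\equiv e\), the cocycle identity gives
\begin{equation}\label{eq:split}
\Delta^{(n)}(x)=\big[g^{(n)}(x+\delta_k)-g^{(n)}(x)\big]+\big[g^{(j)}(x+\delta_k+e)-g^{(j)}(x+\delta_k)\big].
\end{equation}

\textit{Second, the constants agree.} Take \(n=q\) and \(e=e_k\). Let \(\delta=\eta/q\) with \(\eta\) small and fixed, and consider the intervals \(I_i=-i\alpha+[\delta,4\delta]\) for \(0\le i<q\). On each of them the first bracket in \eqref{eq:split} has derivative \(O(|\delta_k|q^2/\eta^2)=o(q)\).

Choose \(\omega_k\to\infty\) with \(\omega_k|j|=o(q)\). All but \(o(q)\) of the \(I_i\) are at distance at least \(\omega_k/q\) from the singular points of \(g^{(j)}\). On those, the second bracket has derivative \(O(|e_k|q^2/\omega_k)=o(q)\). Since \(D=\varphi+\Delta\), it follows from \eqref{eq:meas} that
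\begin{equation}\label{eq:D}
D^{(q)}(\cdot+\delta)-D^{(q)}\to0\quad\text{in measure on }\bigcup_i\big(-i\alpha+[\delta,3\delta]\big).
\end{equation}
At \(-i\alpha+t\in I_i\) we have \((D^{(q)})''=(A-A')t^{-2}+O(q/\eta)+O(q^2)\). If \(A\ne A'\) and \(\eta\) is small, second differences contradict \eqref{eq:D} as before. So \(A=A'\), and the intervals to the left of the points \(-i\alpha\) give \(B=B'\).

Now \(D'\) is integrable on \((0,1)\). By the mean ergodic theorem, \(\int_0^\delta(D')^{(q)}(\cdot+t)\,dt\to\eta\int_0^1D'\) in \(L^1\). So \eqref{eq:D} gives \(D(1^-)=D(0^+)\), that is, \(c(f)=c(g)\). By (a), \(D\) is a coboundary, and hence so is \(\Delta\). In particular
\begin{equation}\label{eq:rigid}
\Delta^{(n)}\to0\quad\text{in measure as }\|n\alpha\|\to0 .
\end{equation}

\textit{Third, \(\theta\in\Z+\Z\alpha\).} We use a dichotomy familiar from \cite{KrL}. Suppose that \(a_{k+1}|t_k|\le1/4\) for all large \(k\). Then the congruence \(t_{k+1}\equiv a_{k+1}t_k+t_{k-1}\) modulo \(1\) is an equality. The sequences \(e_k\) and \(q_k\) satisfy the same recurrence, so the solution \((j,\delta_k)\) of \eqref{eq:sys} is eventually independent of \(k\). As \(\delta_k\to0\), we get \(\theta\equiv j\alpha\).

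Otherwise, pass to a subsequence with \(a_{k+1}|t_k|>1/4\). Then \(q|e_k|<4|t_k|\), so \eqref{eq:sys} gives \(q\delta_k=t_k(1+o(1))\). Put
\[
b=\Big\lceil\frac1{|t_k|\log q}\Big\rceil,\qquad n=bq,\qquad e=be_k,\qquad s=b|t_k| .
\]
Then \(1/\log q\le s\to0\) and \(|e|\le4s/q\to0\). Also \(\log n\sim\log q\), because \(b\le4a_{k+1}+1\) and \(\alpha\) is of Roth type.

By Lemma \ref{lem:shear} with \(J=n\) and \(r=|\delta_k|\), the first bracket in \eqref{eq:split} has modulus \((A-B+o(1))\,s\log q\) in measure. For the second bracket use the same lemma with \(J=|j|+q/\sqrt{\log q}=o(q)\) and \(r=4s/q\). It shows that this bracket is \(o(s\log q)\) in measure. Since \(s\log q\ge1\), this contradicts \eqref{eq:rigid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
We begin with a remark on the case \(\Gamma=\Gamma'\). Apply Lemma \ref{lem:section} with \(\Lambda_0=\Lambda\) to represent \(T'\) over \(\alpha\) under a roof \(g_0\) of mean \(m\). If \(\det L<0\), the constants of \(g_0\) are \((B',A')\). If \(\det L>0\), they are \((A',B')\). In the second case \(\det L=m'/m\) by \eqref{eq:det}, and so \(c(g_0)=c(g)\).

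If (3) holds, then \(\Gamma=\Gamma'\) and \(\det L>0\). By Lemma \ref{lem:coh}(a), \(f-g_0\) is a coboundary, which gives (2). Clearly (2) implies (1).

Assume (1). By Theorem \ref{thm:main} and Proposition \ref{prop:comm}, \(\beta\) is of Roth type and \eqref{eq:coh} holds. Let \(\lambda=(\theta,y)\in L^{-1}\Lambda'\). The density \(\tau'(L\cdot+w)\) is invariant under \(\lambda\). So \(\tau(\cdot+\lambda)-\tau\) is the coboundary of \(u_\lambda=u(\cdot+\lambda)-u\).

For \(\lambda_1\in\Lambda\), the function \(u_\lambda(\cdot+\lambda_1)-u_\lambda\) is invariant under the vertical flow, hence constant. These constants define a homomorphism from the finite group \(\Lambda/k\Lambda\) to \(\R\), so they vanish. Thus \(u_\lambda\) is defined on \(M\).

A vertical translation changes \(\tau\) by a coboundary. Therefore \(f(\cdot+\theta)-f\) is a coboundary for the rotation, and \(\theta\in\Z+\Z\alpha\) by Lemma \ref{lem:coh}(b). So \(\lambda\) differs from a vector of \(\Lambda\) by a vertical vector. As \(\lambda\in\Q\Lambda\), we get \(\lambda\in\Lambda\). This proves \(L^{-1}\Lambda'\subset\Lambda\). The same argument with the two flows exchanged gives the opposite inclusion.

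Hence \(\Gamma=\Gamma'\) and \(k=1\). Now \eqref{eq:coh} says that \(f-g_0(\cdot+\theta)\) is a coboundary for some \(\theta\). By Lemma \ref{lem:coh}(b), \(f\) and \(g_0\) have the same constants. Since \(A>B\) and \(A'>B'\), this forces \(\det L>0\). With \eqref{eq:det} we obtain (3).

Finally, let \(\alpha=\beta\) and \(m=m'\), so that \(L\) is the identity. For an algebraic joining, Lemma \ref{lem:coh}(b) shows that \(w\) lies on the vertical line through \(0\). We may therefore take \(w=0\), after changing \(u\). On the base, \eqref{eq:coh} becomes \(f-g=u(\cdot+\alpha)-u\). Measurable solutions are unique up to a constant, so \(u\) is continuous by Lemma \ref{lem:coh}(a).
\end{proof}

\section{\textbf{Liouville rotation numbers}}\label{sec:liouville}
The idea is that a Dehn twist along a thin annulus of almost closed orbits changes the rotation number, while it moves only a set of small area.

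\begin{proof}[Proof of Theorem \ref{thm:liouville}]
Area-preserving flows correspond to closed \(1\)-forms, by contracting the area form with the vector field. The rotation number is the slope of the cohomology class, up to \(GL_2(\Z)\). Let \(\omega\) be the form of \(\phi\). Let \(\Sigma\) be a smooth closed cross-section to the ergodic component, and normalize the flux through it to be \(1\).

On a flow box \(\Sigma\times[0,\e]\) with coordinates \((x,s)\) we have \(\omega=dx\). Let \(b\) be a smooth probability density supported in \((0,\e)\). For \(r=p/q\) close to \(\alpha\), put
\[
\omega_r=\omega+(\alpha-r)\,b(s)\,ds .
\]
The flow \(\phi^r\) of \(\omega_r\) has the same invariant discs as \(\phi\), and its return map to \(\Sigma\) is the rotation by \(r\).

There is an interval of length \(c/q\) in \(\Sigma\) all of whose iterates stay \(c/q\) away from the singular points of the return time. Its orbits under \(\phi^r\) are closed; let \(F(x)\) be their periods. Given \(n\), cut the interval into \(2^n\) equal parts. One of them sweeps out an annulus of normalized area at most \(2^{-n}\). Let \(\chi\) increase smoothly from \(0\) to \(1\) inside this part. Define
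\[
\Psi(\phi^r_tx)=\phi^r_{t+\chi(x)F(x)}x
\]
on the annulus, and let \(\Psi\) be the identity elsewhere. Then \(\Psi\) is a smooth Dehn twist that preserves the area and the form \(\omega_r\).

In the annulus each return to \(\Sigma\) takes time \(O(\log q)\). By Gronwall's inequality, the derivatives of order \(k\) of the flow during one return, and those of the return time, are \(O(q^{C_k})\). In special flow coordinates, \(\Psi\) is expressed through sums of at most \(2q\) return times. Hence \(\|\Psi^{\pm1}\|_{C^k}\le C_{k,n}q^{C_k}\). Since \(\Psi_*\omega-\omega=\Psi_*(\omega-\omega_r)-(\omega-\omega_r)\), we get, with new constants,
\begin{equation}\label{eq:twist}
\|\Psi_*\omega-\omega\|_{C^k}\le C_{k,n}\,q^{C_k}\,|\alpha-p/q| .
\end{equation}
As \(\alpha\) is Liouville, for given \(k\) and \(n\) we can make this as small as we wish.

The integral of \(\omega\) along the core of the annulus is \(\pm(q\alpha-p)\ne0\), while that of \(\omega_r\) is zero. So \([\Psi_*\omega]-[\omega]\) is a non-zero multiple of \([\omega_r]\). In particular \([\Psi_*\omega]\) and \([\omega]\) have different slopes.

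Choose such twists \(\Psi_1,\Psi_2,\dots\) inductively, with \(\Psi_n\) supported on a set of area at most \(2^{-n}\). For \(w\in\{0,1\}^{\mathbb N}\) put
\[
\Phi^w_n=\Psi_1^{w_1}\circ\dots\circ\Psi_n^{w_n},\qquad\omega_n^w=(\Phi_n^w)_*\omega .
\]
Then \(\omega^w_n-\omega^w_{n-1}=(\Phi^w_{n-1})_*\big((\Psi_n^{w_n})_*\omega-\omega\big)\). Only finitely many maps \(\Phi^w_{n-1}\) occur at stage \(n\). By \eqref{eq:twist} we can therefore make \(\|\omega_n^w-\omega^w_{n-1}\|_{C^n}\) smaller than any prescribed bound, simultaneously for all \(w\).

Let these bounds decrease fast enough. Then \(\omega^w_n\) converges in \(C^\infty\) to a closed form \(\omega^w\) as close to \(\omega\) as we wish. The \(2^n\) classes \([\omega_n^w]\) have distinct slopes, and so do the limits \([\omega^w]\). Each \(\omega^w\) agrees with \(\omega\) on the closed invariant discs. Being close to \(\omega\), it has the same non-degenerate zeros and no others.

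The maps \(\Phi_n^w\) and \(\Phi^w_{n-1}\) differ on a set of area at most \(2^{-n}\), and so do their inverses. Hence \(\Phi_n^w\) converges almost everywhere to an invertible area-preserving map \(\Phi^w\). Since \(\Phi^w_n\) conjugates \(\phi\) to the flow of \(\omega_n^w\), the limit \(\Phi^w\) conjugates \(\phi\) to the flow of \(\omega^w\). We have obtained continuum many rotation numbers, and each \(GL_2(\Q)\)-class is countable.
\end{proof}

\end{document}
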